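\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bool}{\{0,1\}}
\newcommand{\FORMULA}{\mathsf{FORMULA}}
\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator*{\Exp}{\mathbf{E}}

\title{Lower Bounds and Algorithms for Number-on-Forehead Protocols\\ and Formulas beyond $\log n$ Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-party number-on-forehead model, the known lower bounds for explicit $n$-bit functions decay exponentially with $k$, and they say nothing once $k\ge\log n$. The same loss limits the results of Kabanets, Koroth, Lu, Myrisiotis and Oliveira on $\FORMULA[s]\circ\cG$, the class of size-$s$ de Morgan formulas with leaves from a class $\cG$ of low communication complexity. We make the loss polynomial, for a function in $\ENP$. For an absolute constant $c$, we show that:
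\begin{itemize}
\item There is a function $f\in\ENP$ that, for infinitely many $n$, has $k$-party randomized communication complexity $\Omega(n/(k^c\log n))$ for all $k\le(n/\log n)^{1/c}$ and all balanced partitions of the input. In particular, $n^{0.99}$ bits are needed by $n^{\Omega(1)}$ players. We also get an exponentially small discrepancy bound for $n^{\Omega(1)}$ players.
\item Computing $f$ in $\FORMULA[s]\circ\cG$ requires
\[
s=\Omega\!\left(\frac{n^2}{k^{2c}\cdot R^{(k)}(\cG)^2\cdot\log^4 n}\right).
\]
Hence $f$ has no formulas of size $n^{1.99}$ over polynomial threshold functions of degree $n^{\delta}$, for some $\delta>0$.
\item For every fixed $k$, there is a nontrivial deterministic \#SAT algorithm for formulas of size $n^{1.99}$ whose leaves are $k$-party protocols of cost $n^{o(1)}$. This answers a question of Kabanets et al.
\end{itemize}
\end{abstract}

\tableofcontents

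\section{Introduction}

In the number-on-forehead (NOF) model \cite{CFL83}, an $n$-bit input is divided into $k$ parts, and player $i$ sees every part except the $i$th. Babai, Nisan and Szegedy \cite{BNS92} proved that Generalized Inner Product needs $\Omega(n/(k4^k))$ bits of communication. Later work reduced the base of the exponential to $2$ for other functions \cite{CT93,Raz00}. All these bounds are trivial for $k\ge\log n$. Going past $\log n$ players is a central open problem in communication complexity, partly because polylogarithmically many players can simulate $\mathsf{ACC}^0$ circuits \cite{HG91,BT94}.

Kabanets, Koroth, Lu, Myrisiotis and Oliveira \cite{KKLMO20} studied the class $\FORMULA[s]\circ\cG$, where the functions in $\cG$ have cheap protocols. The number of players restricts their results in two ways.
\begin{itemize}
\item[--] Their lower bound is $\widetilde\Omega(n^2/(16^k R^2))$ for leaves of $k$-party randomized cost $R$. It therefore covers polynomial threshold functions (PTFs) only up to degree $\frac12\log n$. Their generator has a similar factor, and they observe that removing it needs new multiparty lower bounds.
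\item[--] Their satisfiability algorithm handles only two players. They ask whether there is one for $k$-party NOF leaves.
\end{itemize}
We remove the exponential dependence on $k$ from the lower bounds, with the hard function in $\ENP$. We also give the requested algorithm for every fixed $k$.

\subsection{Results}

A \emph{balanced $k$-partition} divides the $n$ variables into $k$ parts of size at least $\lfloor n/k\rfloor$. For a given partition, $D^{(k)}$ denotes deterministic NOF complexity, and $R^{(k)}$ denotes public-coin NOF complexity with error $1/3$. We write $f_n$ for the restriction of $f$ to $n$-bit inputs.

\subsubsection{Lower bounds}

\begin{theorem}[Lower bounds]\label{thm:lb}
There are a constant $c$ and a function $f\in\ENP$ such that, for infinitely many $n$, the following hold for every $2\le k\le(n/\log n)^{1/c}$ and every balanced $k$-partition.
\begin{enumerate}
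\item $D^{(k)}(f_n)>n/k^c$ and $R^{(k)}(f_n)=\Omega\big(n/(k^c\log n)\big)$.
\item If $f_n\in\FORMULA[s]\circ\cG$ and every function in $\cG$ has $R^{(k)}\le R$, where $R\ge1$, then
\[
s=\Omega\!\left(\frac{n^2}{k^{2c}\cdot R^2\cdot\log^4 n}\right).
\]
\item Under some distribution, the $n^2$-bit function $f_n(x^1)\oplus\dots\oplus f_n(x^n)$ has $k$-party discrepancy at most $2\cdot2^{-\Omega(n/(k^c\log n))}$. Here each $x^j$ is divided by the given partition.
\end{enumerate}
The hidden constants are absolute.
\end{theorem}

To our knowledge, Item 1 is the first nontrivial lower bound for $k\ge\log n$ players for any function in $\ENP$, even against deterministic protocols. It is optimal up to the factor $\poly(k)\log n$. Hard functions exist by counting, and recent range-avoidance algorithms \cite{CHR24,Li24} can place such functions in the larger class $\mathsf{S}_2\mathsf{E}$. The bounds of \cite{BNS92,KKLMO20} remain stronger in other respects: they are for a function in $\mathsf P$, they hold at all lengths, and they hold on average over uniform inputs.

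A PTF of degree $k-1$ has $R^{(k)}=O(k^2\log k\log n)$ \cite{Nis94,Vio15}. A symmetric function of $N$ conjunctions, each of fan-in at most $k-1$, has $D^{(k)}=O(k\log N)$ \cite{HG91}. Taking $k=\lfloor n^\delta\rfloor+1$ in Item 2 gives the following.

\begin{corollary}[Formulas over high-degree gates]\label{cor:ptf}
For every $\gamma>0$ there is $\delta>0$ such that $f\notin\FORMULA[n^{2-\gamma}]\circ\cG$, where $\cG$ consists of all PTFs of degree $n^\delta$ and all $\mathsf{SYM}\circ\mathsf{AND}$ circuits of size $2^{n^\delta}$ and bottom fan-in $n^\delta$.
\end{corollary}

By \cite{BT94}, this class $\cG$ contains all $\mathsf{ACC}^0$ circuits of quasipolynomial size.

\subsubsection{Satisfiability algorithms}

The lower bounds come from a counting algorithm whose savings degrade only polynomially with $k$.

\begin{theorem}[Counting]\label{thm:count}
There is a constant $c_0$ with the following property. Let $2\le k\le n$, and let $k$ Boolean functions on $\bool^n$ be given, each as a truth table over at most $n-b$ of the variables. The number of inputs that satisfy all of them can be computed deterministically in time $2^{n-b/k^{c_0}}\cdot\poly(n)$.
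\end{theorem}

When the missing sets form a partition, this is the problem of counting $k$-cliques in a $(k-1)$-uniform hypergraph. Exhaustive search for hypercliques was beaten very recently by Alman, Li, Pant, Pratt and Williams \cite{ALPPW26}, by Fischer \cite{Fis26}, and, for 3-uniform hypergraphs, by Chan, Itakura, Ma and Yu \cite{CIMY26}. We claim no priority for faster hyperclique algorithms, and we have not compared the dependence on $k$ in those papers with ours. Our application needs polynomial dependence, so we prove Theorem~\ref{thm:count} in full, without using their results.

A variant of the algorithm counts the satisfying assignments of formulas exactly. Each leaf is given by its protocol tree, with a truth table at every node.

\begin{theorem}[\#SAT for formulas of NOF protocols]\label{thm:sat}
For every fixed $k\ge2$ there are $\gamma_k>0$ and a deterministic \#SAT algorithm for formulas of size $2\le s\le n^2$ whose leaves are deterministic $k$-party NOF protocols of cost at most $D$, for a common balanced partition. It runs in time
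\[
2^{n-t}\cdot\poly(n),\quad\text{where}\quad t=\left\lfloor\frac{\gamma_k\cdot n}{\sqrt s\cdot\log s\cdot(D+\log s)}\right\rfloor .
\]
\end{theorem}

Up to the constant $\gamma_k$, these savings are at least those of the two-party algorithm in \cite{KKLMO20}.

\subsection{Techniques}

We call the $k$ input functions \emph{tables}. Each table ignores some variables, but the product of two tables need not ignore any. Our goal is to rewrite the product of all tables as a short sum of products, in each of which many tables ignore a \emph{common} set. Those tables can then be multiplied together without visiting the whole cube.

Here is the basic identity in its simplest form. Suppose that a table $f(\rho,x)$ ignores the strings $u_1,u_2,\dots$, each as long as $x$, where $\rho$ is an index. Write
\[
f(\rho,x)=\underbrace{f(\rho,x)+\sum_{\rho'\ne\rho}f(\rho',u_{\rho'})}_{g}\;+\;\underbrace{\Big(-\sum_{\rho'\ne\rho}f(\rho',u_{\rho'})\Big)}_{h}.
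\]
The table $h$ ignores $x$. After the change of variables that swaps $x$ with $u_\rho$, the table $g$ ignores $\rho$. We apply this to $t$ tables at once, with the same index $\rho$ and with different \emph{slots} $x_1,\dots,x_t$, and we expand the product.

\medskip\noindent\textbf{Splitting (informal).} The product is a sum of $t+1$ terms. In one term, all $t$ tables ignore $\rho$. In each of the others, one of the tables ignores its slot.
\medskip

We repeat this with new tables and the same slots. Either $t$ tables merge at once, or tables accumulate in the $t$ slots. This reduces $k$ tables to $k/t+2t$, at a cost polynomial in $k$. Two such reductions leave $O(k^{1/3})$ tables, and we recurse until Strassen's algorithm applies. To allow exponentially many values of $\rho$, we run many copies of the swap in parallel, driven by an error-correcting code. The table $h$ then has low degree in its slot, which is almost as useful as ignoring it.

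The identity is in the spirit of Pan's trilinear aggregation \cite{Pan80}, and the code plays the role of a Nisan--Wigderson design \cite{NW94}. The recent refutations of the Exponential Time Hypothesis \cite{Cla26,Ope26} also compute sums of products quickly. In particular, \cite{Cla26} expands a tensor network into terms that are each merged in their own way (see \cite{Maj26}), and we follow this general plan with a different identity.

For the lower bounds we use Williams's algorithmic method \cite{Wil13}. A nondeterministic machine guesses a protocol for a PCP proof and checks it with Theorem~\ref{thm:count}. As in the work of Alman and Chen on rigid matrices \cite{AC19}, the guessed object is exponentially large but shorter than the proof. Real-valued approximations are checked by a sum of squares, following \cite{Wil18,CW19}. We do not need a rectangular PCP \cite{BHPT20}, because Theorem~\ref{thm:count} allows arbitrary missing sets. The passage from protocols to formulas by approximating polynomials is due to Tal \cite{Tal17} and to \cite{KKLMO20}.

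\subsection{Concluding remarks}

Our hard function lies in $\ENP$ and is hard infinitely often. Finding such a function in $\mathsf{NP}$ remains open. So do a discrepancy bound under the uniform distribution and a version of Theorem~\ref{thm:sat} with $\gamma_k=1/\poly(k)$. The constant $c$ is large, and we have not tried to optimize it. We do not settle the question of \cite{KKLMO20} about $\FORMULA[n^{2.01}]\circ\mathsf{XOR}$.

\subsection{Organization}

Section~\ref{sec:prelim} collects the results that we cite. Section~\ref{sec:lb} derives Theorem~\ref{thm:lb} from Theorem~\ref{thm:count}, which is proved in Section~\ref{sec:count}. Section~\ref{sec:sat} proves Theorem~\ref{thm:sat}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms have base $2$, and $\ENP=\mathsf{TIME}[2^{O(n)}]^{\mathsf{NP}}$. The size of a formula is its number of leaves. Algorithms run on a random-access machine. A nondeterministic multitape machine can simulate such a machine with overhead polylogarithmic in the running time \cite{GS89}.

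\subsection{Communication complexity}

Fix a $k$-partition. A \emph{cylinder intersection} is a product $\chi=\chi_1\cdots\chi_k$ of $\bool$-valued functions, where $\chi_i$ ignores part $i$. For $g\colon\bool^n\to\mathbb R$, define (cf.~\cite{LS09})
\[
\mu(g)=\min\Big\{\sum_j|\alpha_j| : g=\sum_j\alpha_j\chi^{(j)}\Big\},\qquad
\mu_\varepsilon(f)=\min\{\mu(g):\|f-g\|_\infty\le\varepsilon\},
\]
where the $\chi^{(j)}$ are cylinder intersections. A product of cylinder intersections is again one, so the norm $\mu$ is submultiplicative.

A deterministic protocol of cost $D$ computes a sum of at most $2^D$ cylinder intersections, one per accepting transcript. By averaging, a randomized protocol for $f$ with cost $R$ and error $\varepsilon$ gives $\mu_\varepsilon(f)\le2^R$. The \emph{discrepancy} of $f$ under a distribution $\nu$ is $\disc_\nu(f)=\max_\chi|\Exp_\nu[(-1)^f\chi]|$.

\subsection{Approximating polynomials}

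\begin{theorem}[\cite{Rei11,BNRdW07}; {\cite[Section 5.2]{KKLMO20}}]\label{thm:approx}
Let $F$ be a de Morgan formula with $s\ge2$ leaves, and let $0<\varepsilon\le1/3$. There is a multilinear polynomial of degree $O(\sqrt s\log(1/\varepsilon))$ within $\varepsilon$ of $F$ on $\bool^s$. Moreover, such a polynomial of degree $d=O(\sqrt s\log s\log(1/\varepsilon))$ can be computed in time $s^{O(d)}$.
\end{theorem}

A polynomial of degree $d$ as above has at most $(s+1)^d$ monomials. By M\"obius inversion, its coefficients are at most $2^{d+1}$ in absolute value.

\subsection{Probabilistically checkable proofs}

A map $q\colon\bool^r\to\bool^r$ is a \emph{projection} if each output bit is a constant, an input bit, or a negated input bit.

\begin{theorem}[\cite{BV14}]\label{thm:pcp}
Let $\mathcal L\in\mathsf{NTIME}[2^m]$. Given an input of sufficiently large length $m$, one can compute in time $\poly(m)$ a number $r\le m+O(\log m)$, projections $q_1,\dots,q_\ell$ on $r$ bits, and a 3-CNF $\Psi$ on $\ell$ variables, such that the following hold.
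\begin{itemize}
\item If the input is in $\mathcal L$, then some $\pi\colon\bool^r\to\bool$ satisfies $\Psi(\pi(q_1(z)),\dots,\pi(q_\ell(z)))=1$ for all $z$.
\item Otherwise, every $\pi$ satisfies this for at most half of the $z\in\bool^r$.
\end{itemize}
\end{theorem}

We also use that some unary language lies in $\mathsf{NTIME}[2^m]\setminus\mathsf{NTIME}[2^m/m]$ \cite{Zak83}.

\subsection{Matrix multiplication}

Over any field, two $N\times N$ matrices can be multiplied with $O(N^{\log 7})$ operations \cite{Str69}. An $N\times N^{0.172}$ matrix and an $N^{0.172}\times N$ matrix can be multiplied with $N^2\cdot\poly(\log N)$ operations \cite{Cop82}.

\section{Lower bounds}\label{sec:lb}

All three items of Theorem~\ref{thm:lb} follow from one bound on the approximate cylinder norm.

\begin{theorem}\label{thm:norm}
There are an integer $c$ and a function $f\in\ENP$ such that, for infinitely many $n$, for every $k\ge2$ with $k^c\log n\le n$, and for every balanced $k$-partition,
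\[
\mu_{n^{-c}}(f_n)>2^{n/k^c}.
\]
\end{theorem}

\begin{proof}
Let $\mathcal L$ be a unary language in $\mathsf{NTIME}[2^m]\setminus\mathsf{NTIME}[2^m/m]$, and apply Theorem~\ref{thm:pcp} to $1^m$. We pad the queries with zeros and the randomness with unused bits, so that $r=n:=m+\lceil C\log m\rceil$ for a constant $C$. Note that $n$ determines $m$. We may assume that $\Psi$ has at most $n^{C'}$ clauses, for a constant $C'$, each with three literals.

Let $f_n$ be the lexicographically first $\pi$ that is accepted for all $z$. Set $f_n=0$ if there is no such $\pi$, or if $n$ is not of the above form. Prefix search with an $\mathsf{NP}$ oracle finds the truth table of $f_n$ in time $2^{O(n)}$, so $f\in\ENP$.

Let $c$ be a large integer, and put $\varepsilon=n^{-c}$. Suppose that for all large $n$ there are an admissible $k$ and a partition with $\mu_\varepsilon(f_n)\le2^{n/k^c}$. We show that $\mathcal L\in\mathsf{NTIME}[2^m/m]$.

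\paragraph{A short description of the proof.}
Put $A=2^{\lceil n/k^c\rceil}$ and $N=2(n+1)A^2/\varepsilon^2$. Take $g=\sum_j\alpha_j\chi^{(j)}$ within $\varepsilon$ of $f_n$, with $\sum_j|\alpha_j|=A$; the empty cylinder intersection can absorb any slack. Sample $N$ terms independently with probabilities $|\alpha_j|/A$. By Hoeffding's inequality, the resulting estimate of $g(x)$ errs by more than $\varepsilon$ with probability at most $2e^{-(n+1)}<2^{-n}$. Hence some function of the form
\begin{equation}\label{eq:h}
h=\frac AN\sum_{j=1}^N\pm\chi^{(j)}
\end{equation}
is within $2\varepsilon$ of $f_n$ everywhere. For large $n$ we have $N+1\le2^{2n/k^c}n^{2c+2}$.

\paragraph{The machine.}
On input $1^m$, guess an admissible $k$, a balanced partition, and a function $h$ of the form \eqref{eq:h}. Each $\chi^{(j)}$ is guessed as $k$ truth tables on at most $n-\lfloor n/k\rfloor$ variables. For a literal $\lambda$ on the $i$th variable of $\Psi$, let $u_\lambda(z)=1-h(q_i(z))$ if $\lambda$ is positive, and $u_\lambda(z)=h(q_i(z))$ if it is negated. Compute
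\[
\Phi=\sum_{(\lambda_1\vee\lambda_2\vee\lambda_3)\in\Psi}\ \Exp_z\Big[\big(u_{\lambda_1}(z)\,u_{\lambda_2}(z)\,u_{\lambda_3}(z)\big)^2\Big]
\]
exactly, and accept if $\Phi<1/128$.

\paragraph{Correctness.}
Suppose $1^m\in\mathcal L$, and let $h$ be within $2\varepsilon$ of $f_n$. For each clause and each $z$, one factor is at most $2\varepsilon$ in absolute value and the other two are at most $2$. So $\Phi\le64\varepsilon^2n^{C'}<1/128$, provided $c\ge C'$ and $n$ is large.

Suppose $1^m\notin\mathcal L$, and let $h$ be any guess. Define $\pi(y)=1$ if and only if $h(y)\ge1/2$. A literal $\lambda$ that $\pi$ falsifies on $z$ has $u_\lambda(z)\ge1/2$. For at least half of the $z$, some clause is falsified. So $\Phi\ge\frac12\cdot\frac1{64}$, and the machine rejects.

\paragraph{Running time.}
Each summand of $\Phi$ expands into at most $(N+1)^6$ terms. Each term is a known rational multiple of the average of a product of $6k$ Boolean functions, each of which is constant or of the form $\chi^{(j)}_i\circ q$. Since $q$ is a projection, such a function depends on at most $n-\lfloor n/k\rfloor$ bits of $z$. We have $6k\le k^4$ and $\lfloor n/k\rfloor\ge n/k^2$. Thus Theorem~\ref{thm:count} computes each average in time $2^{n-n/k^{c_1}}\poly(n)$, where $c_1=4c_0+2$. The total time, including the guessing, is at most
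\[
2^{\,n-n/k^{c_1}+12n/k^c}\cdot n^{12c+O(1)},
\]
where the $O(1)$ does not depend on $c$. If $c\ge c_1+5$, then $12n/k^c\le n/(2k^{c_1})$. Also, $k^c\log n\le n$ gives $n/k^{c_1}\ge2^{c-c_1}\log n$. So the time is at most
\[
2^n\cdot n^{12c+O(1)-2^{c-c_1-1}}.
\]
Since $2^n\le2m^C2^m$, this is below $2^m/m$ for a large enough $c$, even after simulation on a multitape machine. We hardwire the finitely many small inputs and obtain a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take $c$, $f$ and $n$ from Theorem~\ref{thm:norm}, fix $k$ and a partition, and let $\varepsilon=n^{-c}$.

\emph{Item 1.} We have $2^{D^{(k)}(f_n)}\ge\mu(f_n)>2^{n/k^c}$. For a randomized protocol, $O(\log n)$ repetitions reduce the error to $\varepsilon$. So $\mu_\varepsilon(f_n)\le2^{O(R^{(k)}(f_n)\log n)}$.

\emph{Item 2.} Let $f_n=F(g_1,\dots,g_s)$. We may assume $2\le s\le n^2$. Give each $g_i$ a randomized protocol $P_i$ with error $\varepsilon/(2s)$ and cost $R'=O(R\log n)$. Let $p$ be within $\varepsilon/2$ of $F$, with degree $d=O(\sqrt s\log n)$. For each fixing of the coins,
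\[
\mu\big(p(P_1,\dots,P_s)\big)\le(s+1)^d\cdot2^{d+1}\cdot2^{dR'}=2^{O(\sqrt s\,R\log^2n)}.
\]
The average of $p(P_1,\dots,P_s)$ over the coins obeys the same bound. It is within $\varepsilon/2$ of the average of $F(P_1,\dots,P_s)$, which is within $\varepsilon/2$ of $f_n$. Hence $\sqrt s\,R\log^2n=\Omega(n/k^c)$.

\emph{Item 3.} We use Levin's proof of the XOR lemma \cite{Lev87}, in the form used for linear sums in \cite{CLW20}. Fix an odd $q=O(\log n)$ such that the majority of $q$ independent bits, each wrong with probability at most $1/4$, is wrong with probability at most $\varepsilon$. Put $t=\lfloor n/(qk^c)\rfloor$. We may assume $t\ge1$. Let $\varphi=(-1)^{f_n}$, and let
\[
\mathcal K=\{g:\|g\|_\infty\le1,\ \mu(g)\le2^{t-1}\}.
\]
No $g\in\mathcal K$ has $\varphi g\ge1/2$ everywhere. Otherwise $v=(1-g)/2$ takes values in $[0,1]$ and is within $1/4$ of $f_n$. Then $\sum_{i>q/2}\binom qi v^i(1-v)^{q-i}$ is within $\varepsilon$ of $f_n$ and has norm at most $2^{tq}\le2^{n/k^c}$, contradicting Theorem~\ref{thm:norm}. The set $\mathcal K$ is convex, compact and symmetric. By the minimax theorem, there is a distribution $\nu$ with $|\Exp_\nu[\varphi g]|\le1/2$ for all $g\in\mathcal K$.

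Let $\Delta_j$ be the discrepancy of the XOR of $j$ copies of $f_n$ under $\nu^j$, with $\Delta_0=1$. For a cylinder intersection $\chi$ on $j$ copies, let
\[
T(x)=\Exp_{y\sim\nu^{j-1}}\big[\varphi(y^1)\cdots\varphi(y^{j-1})\,\chi(x,y)\big].
\]
Restrictions of $\chi$ are cylinder intersections, so $\|T\|_\infty\le\Delta_{j-1}$ and $\mu(T)\le1$. The first bound gives $\Delta_j\le\Delta_{j-1}$. If $j\le t$ and $\Delta_{j-1}\le2^{-(j-1)}$, then $2^{j-1}T\in\mathcal K$, and so $\Delta_j\le2^{-j}$. By induction, $\Delta_n\le\Delta_t\le2^{-t}$.
\end{proof}

\section{The counting algorithm}\label{sec:count}

In this section we prove Theorem~\ref{thm:count}. We work over $\mathbb F_p$ for a prime $p\le\poly(n)$, and we recover integer answers by Chinese remaindering.

\subsection{Tables and grids}

A \emph{table} is a function $\bool^n\to\mathbb F_p$. It is stored as the list of nonzero coefficients of its multilinear polynomial. We identify a monomial with the indicator vector of its variables. An \emph{instance} is a list of tables, and its \emph{value} is the sum of their product over $\bool^n$.

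Let $\cD\subseteq\bool^n$ be closed under changing ones to zeros. The values of a table on $\cD$ and its coefficients on $\cD$ determine each other. Either can be computed from the other in time $|\cD|\cdot\poly(n)$, by M\"obius inversion one variable at a time \cite{BHKK10}. We use this without further comment.

Fix integers $1\le a\le L$.

\begin{definition}
A \emph{grid} is a set of variables arranged in some number of rows and exactly $L$ columns. A table has \emph{spread at most $d$} on a grid $B$ if each of its monomials contains variables from at most $d$ columns of $B$.
\end{definition}

A spread bound is preserved by taking sums of tables and by deleting rows of $B$. The spread of a product is at most the sum of the spreads. A table that ignores $B$ has spread $0$ on $B$.

A \emph{home} for a table is a set of variables of one of the following two kinds.
\begin{itemize}
\item A grid $B$ with $w\ge4$ rows on which the table has spread at most $L/2$. Let $\cD(B)$ be the set of points with at most $L/2$ nonzero columns in $B$. Then $|\cD(B)|\le2^{n-wL}\cdot2^L\cdot2^{wL/2}\le2^{n-L}$.
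\item A set $B$ of $a$ variables that the table ignores. Let $\cD(B)$ be the set of points that are zero on $B$.
\end{itemize}
In both cases $|\cD(B)|\le2^{n-a}$, and all monomials of the table lie in $\cD(B)$. Now take at most $n$ tables with homes, and suppose that we know a home $B$ for their product. Then the product can be computed in time $2^{n-a}\poly(n)$: evaluate the factors on $\cD(B)$, multiply, and interpolate.

\begin{lemma}\label{lem:code}
If $K\ge2eL/a$, there is a map $E\colon\bool^a\to\{0,\dots,K-1\}^L$ such that the images of any two distinct strings agree in at most $a$ positions. It can be found in time $K^L2^a\poly(L,\log K)$.
\end{lemma}

\begin{proof}
Choose the images greedily. Each one excludes at most $\binom LaK^{L-a}\le(eL/(aK))^aK^L\le2^{-a}K^L$ words.
\end{proof}

\subsection{Splitting a table}

\begin{lemma}[Splitting]\label{lem:split}
Let $E$ be as in Lemma~\ref{lem:code}, and let $R$ be a set of $a$ variables. For $j=1,\dots,t$, let $X_j$ be a grid with $w$ rows and let $U_j$ be a grid with $(K-1)w$ rows. Suppose that all these sets are pairwise disjoint, and call their union $M$. Let $f_j$ be a table with spread at most $d_j$ on $U_j$. Then there are an involution $\Pi$ of $\bool^n$, which changes only variables in $M$, and decompositions $f_j=g_j+h_j$, such that:
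\begin{enumerate}
\item $g_j\circ\Pi$ ignores $R$.
\item $h_j$ has spread at most $d_j+a$ on $X_j$.
\item Let $B$ be disjoint from $M$. If a table $f$ ignores $B$, or has spread at most $d$ on $B$, then so does $f\circ\Pi$. The same properties pass from $f_j$ to $g_j$ and $h_j$.
\item If $f$ has a home disjoint from $M$, then $f\circ\Pi$ can be computed in time $2^{n-a}\poly(n)$. If $f_j$ has such a home, then so can $g_j$ and $h_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $U_j$ into grids $U_{j,1},\dots,U_{j,K-1}$ with $w$ rows each, and put $U_{j,0}=X_j$. Write a point as $(\rho,y)$, where $\rho$ is the assignment to $R$. Let $\pi_\rho$ act on $y$ as follows: for every $j$ and every column $\ell$, swap column $\ell$ of $U_{j,0}$ with column $\ell$ of $U_{j,E(\rho)_\ell}$. These swaps are disjoint, so $\pi_\rho$ is an involution. Define $\Pi(\rho,y)=(\rho,\pi_\rho y)$ and
\[
g_j(\rho,y)=\sum_{\rho'\in\bool^a}f_j(\rho',\pi_{\rho'}\pi_\rho y),\qquad
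h_j(\rho,y)=-\sum_{\rho'\ne\rho}f_j(\rho',\pi_{\rho'}\pi_\rho y).
\]
The term $\rho'=\rho$ of $g_j$ equals $f_j(\rho,y)$, so $f_j=g_j+h_j$. Item 1 holds because
\begin{equation}\label{eq:g}
(g_j\circ\Pi)(\rho,y)=\sum_{\rho'}f_j(\rho',\pi_{\rho'}y).
\end{equation}

For Items 2 and 3 it suffices to prove the claims for each fixed $\rho$, since multiplying by the indicator of $\rho$ involves only variables in $R$.

For Item 2, fix $\rho'\ne\rho$ and a column $\ell$ with $E(\rho)_\ell\ne E(\rho')_\ell$. The map $\pi_\rho$ moves the contents of column $\ell$ of $U_{j,0}$ to $U_{j,E(\rho)_\ell}$, and $\pi_{\rho'}$ does not bring them to $U_{j,0}$. So these contents end up in column $\ell$ of $U_j$. Consequently, a monomial of $f_j$ that avoids column $\ell$ of $U_j$ becomes a monomial in $y$ that avoids column $\ell$ of $X_j$. Each monomial of $f_j$ meets at most $d_j$ columns of $U_j$, and the two codewords agree in at most $a$ columns. This proves Item 2.

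Item 3 holds because every $\pi_\rho$ is a permutation of the variables that fixes each variable of $B$.

For Item 4, let $B$ be the home. Membership in $\cD(B)$ does not depend on the variables in $M$. So the values of $f\circ\Pi$ on $\cD(B)$ are a permutation of those of $f$. One pass over $\cD(B)$ computes the sums \eqref{eq:g}, and these give $g_j$ and $h_j$ on $\cD(B)$. By Item 3 we can then interpolate.
\end{proof}

We use the lemma together with the telescoping identity
\begin{equation}\label{eq:tele}
f_1\cdots f_t\;=\;g_1\cdots g_t\;+\;\sum_{j=1}^t g_1\cdots g_{j-1}\,h_j\,f_{j+1}\cdots f_t .
\end{equation}

\subsection{Grouping tables}

Fix $k\ge4$, and set $L=4k^2a$ and $K=k^5$. Since $k^5\ge8ek^2$, Lemma~\ref{lem:code} applies, and we assume that $E$ has been computed. We consider instances with at most $k$ tables, each of which is either \emph{active} or \emph{retired}. An active table comes with a grid. A retired table comes with a set of $a$ variables that it ignores. All these grids and sets are pairwise disjoint.

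\begin{lemma}[Grouping]\label{lem:group}
Let $2\le t\le k$, $w\ge4$ and $k(d+a)\le L/2$. Suppose that an instance has $m$ active tables, each with spread at most $d$ on its grid of $k^7w$ rows. In time $(k+1)^{k^2}2^{n-a}\poly(n)$ we can compute at most $(k+1)^{k^2}$ instances whose values sum to the value of the given one. In each of them:
\begin{itemize}
\item the number of retired tables has grown by at most $m/t$;
\item there are at most $2t$ active tables, each with spread at most $k(d+a)$ on a grid of $w$ rows;
\item the total number of tables has not increased, and it has decreased if $t=2$ and $m\ge4$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $m\ge1$. Set aside $w$ rows of each active table's grid as its home. From one of the grids, also set aside $t$ \emph{slots} $X_1,\dots,X_t$ of $w$ rows each, and $k^2$ \emph{index rows}. Call all other rows \emph{fresh}.

Each active table is either \emph{free} or \emph{placed} in one of the slots. Initially all are free. We maintain the following invariant.
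\begin{itemize}
\item[(a)] Each active table has spread at most $d$ on the grid formed by its home and its fresh rows.
\item[(b)] Each table placed in $X_j$ has spread at most $d+a$ on $X_j$.
\item[(c)] Each retired table ignores its set.
\end{itemize}

While there are at least $t$ free tables, we perform a \emph{round}. Choose free tables $f_1,\dots,f_t$. Let $U_j$ consist of $(K-1)w$ fresh rows of $f_j$, which then cease to be fresh. Let $R$ consist of $a$ variables from an unused index row. Apply Lemma~\ref{lem:split}. Identity \eqref{eq:tele} replaces the instance by $t+1$ instances, which we process separately.
\begin{itemize}
\item \emph{The $j$th summand.} Replace $f_1,\dots,f_{j-1}$ by $g_1,\dots,g_{j-1}$, which stay free. Replace $f_j$ by $h_j$, and place it in $X_j$. No other table changes. In particular, (b) still holds for the tables placed earlier.
\item \emph{The term $g_1\cdots g_t$.} Replace each $f_j$ by $g_j$, and compose every table of the instance with $\Pi$. This does not change the value. Multiply the tables $g_j\circ\Pi$ into one table, and retire it with the set $R$. Declare all remaining active tables free, so that (b) holds vacuously.
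\end{itemize}
The homes, the remaining fresh rows and the sets of earlier retired tables are all disjoint from $M$. So Lemma~\ref{lem:split} shows that the invariant is preserved, and that a round takes time $2^{n-a}\poly(n)$.

Consider one branch of this process. It has at most $m/t\le m/2$ retirements. They divide the branch into at most $m/2+1$ phases. A round needs two free tables, and a round without a retirement places one of them. So each phase has at most $m-1$ rounds, and the branch has at most $(m-1)(m/2+1)\le k^2$ rounds. This bounds the number of instances and the time. It also shows that the rows suffice, because each grid supplies at most
\[
w+tw+k^2+k^2(K-1)w\;\le\;k^2Kw\;=\;k^7w
\]
rows. Here we used $k\ge4$ and $w\ge4$.

At the end of a branch, fewer than $t$ tables are free. We keep them, with their homes as their new grids. For each nonempty slot, we multiply the tables placed in it. By (b), the product has spread at most $k(d+a)\le L/2$ on that slot. So it can be computed in time $2^{n-a}\poly(n)$, and we take the slot as its grid. This leaves at most $2t-1$ active tables.

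Finally, let $t=2$ and $m\ge4$. Either a retirement merged two tables, or the $m$ active tables were replaced by at most three.
\end{proof}

\subsection{Reducing the number of tables}

Call an instance a \emph{$(k,b)$-instance} if it has at most $k$ tables, and these ignore given pairwise disjoint sets of $b$ variables each. For $k\ge4$, define
\[
k'=\begin{cases}k-1&\text{if }k<64,\\ \lfloor9k^{1/3}\rfloor&\text{if }k\ge64.\end{cases}
\]
Note that $3\le k'\le k-1$.

\begin{lemma}[Reduction]\label{lem:reduce}
Let $k\ge4$, $w\ge4$ and $v\ge1$ be integers, and put $a=wv$. Suppose that $b\ge k^{17}w^2v$. The value of a $(k,b)$-instance with exactly $k$ tables is the sum of the values of at most $n^{3k^2}4^{kv}$ $(k',a)$-instances. These can be computed in time $n^{3k^2}4^{kv}2^{n-a}\poly(n)$.
\end{lemma}

\begin{proof}
Let $L=4k^2a$. Since $b\ge k^{14}wL$, each table has spread $0$ on its own grid of $k^{14}w$ rows. Since $n\ge k^{14}L$, the code $E$ can be found in time $2^{n-a}\poly(n)$.

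Declare all tables active, and apply Lemma~\ref{lem:group} twice. The first application uses $t=t_1$ and $d=0$. It leaves active tables with spread at most $ka$ on grids of $k^7w$ rows. The second uses $t=t_2$ and $d=ka$, which is allowed because $k(ka+a)\le2k^2a=L/2$. It leaves active tables with spread at most $L/2$ on grids of $w$ rows.

If $k<64$, take $t_1=t_2=2$. Then at most $k-1$ tables remain. If $k\ge64$, take $t_2=\lceil k^{1/3}\rceil\le2k^{1/3}$ and $t_1=t_2^2\le k$. Then the number of remaining tables is at most
\[
\frac k{t_1}+\frac{2t_1}{t_2}+2t_2\;\le\;9k^{1/3}.
\]

It remains to make each active table ignore $a$ variables. Divide the $L$ columns into windows of $2v$ columns. A monomial meets at most $L/2$ columns, so it avoids at least $v$ columns of some window. There are at most $L4^v$ ways to choose a window and $v$ of its columns. Assign each monomial to the first choice that it avoids. This writes the table as a sum of at most $L4^v$ tables, each of which ignores $wv=a$ variables of its grid. We expand the product of these sums. The total number of instances is at most
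\[
(k+1)^{2k^2}(L4^v)^k\le n^{3k^2}4^{kv}.\qedhere
\]
\end{proof}

We now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Define $\Lambda(3)=16$ and, for $k\ge4$,
\[
\Lambda(k)=\max\{\Lambda(k-1),\ k^{21}\Lambda(k')^2\}.
\]
We claim that, for an absolute constant $A\ge3$ and all $k\ge3$, the value of a $(k,b)$-instance can be computed in time
\begin{equation}\label{eq:time}
n^{Ak^3}\cdot2^{n-b/\Lambda(k)}.
\end{equation}

Let $k=3$. After adding constant tables if needed, we have three tables that ignore disjoint sets of $b'=\lfloor b/3\rfloor$ variables. For each assignment to the other variables, the sum is the trace of a product of three $2^{b'}\times2^{b'}$ matrices. Strassen's algorithm gives total time $2^{n-3b'}7^{b'}\poly(n)\le2^{n-b/16}\poly(n)$.

Let $k\ge4$. Since $\Lambda$ is nondecreasing, we may assume that there are exactly $k$ tables. Put
\[
w=4k\Lambda(k'),\qquad v=\lfloor b/(k^{17}w^2)\rfloor .
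\]
Then $k^{17}w^2=16k^{19}\Lambda(k')^2\le\Lambda(k)$. If $v=0$, then $b<\Lambda(k)$, and exhaustive search meets the bound \eqref{eq:time}. Otherwise we apply Lemma~\ref{lem:reduce} and recurse. Since $a/\Lambda(k')=4kv$, the time is at most
\[
2\cdot n^{3k^2}4^{kv}\cdot n^{A(k-1)^3}2^{n-4kv}\;\le\;n^{Ak^3}2^{n-2kv}.
\]
As $2kv\ge v+1>b/\Lambda(k)$, the claim follows.

Next we show that $\Lambda(k)\le k^C$ for a constant $C$. Choose $C\ge126$ so that this holds for all $3\le k<9^{12}$. For $k\ge9^{12}$ we have $k'\le k^{5/12}$. By induction, $k^{21}\Lambda(k')^2\le k^{21+5C/6}\le k^C$.

We now remove the factor $n^{Ak^3}$. If $b/k^C\ge2Ak^3\log n$, then \eqref{eq:time} is at most $2^{n-b/(2k^C)}$. Otherwise $2^{b/k^{C+3}}\le n^{2A}$, and we use exhaustive search. In both cases the time is at most $2^{n-b/k^{C+3}}\poly(n)$.

Finally, the missing sets in Theorem~\ref{thm:count} need not be disjoint. We greedily choose pairwise disjoint subsets of them, each of size $\lfloor b/k\rfloor$. Converting the truth tables to coefficient lists takes time $2^{n-b}\poly(n)$. The case $k=2$ is covered by the case $k=3$ after enlarging the constant. The count is at most $2^n$, so the first $n+1$ primes suffice to recover it.
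\end{proof}

\section{Satisfiability algorithms}\label{sec:sat}

An approximating polynomial gives an exact count only when it is summed over a small set of inputs. We therefore need many partial sums at once, in time nearly linear in their number. For two players, \cite{KKLMO20} obtain them by rectangular matrix multiplication. We first prove a $k$-party version of that tool.

\subsection{Thin products of many tables}

\begin{lemma}\label{lem:thin}
For every fixed $k\ge2$ there is $\alpha>0$ such that the following holds. Let $f_1,\dots,f_k$ be tables in variables $(x,z)$, where $|x|=n$ and $|z|\le\alpha n$. Suppose that they ignore pairwise disjoint sets of at least $n/(2k)$ of the $x$-variables. Then the sums $\sum_z\prod_if_i(x,z)$, for all $x\in\bool^n$, can be computed in total time $2^n\poly(n)$.
\end{lemma}

\begin{proof}
Let $H$ be the binary entropy function. Choose rationals $1/(4k)\ge\delta_2>\dots>\delta_k>0$, decreasing so quickly that $\eta_r=\sum_{i>r}\delta_i$ satisfies $H(\eta_r)\le\delta_r/20$ for all $2\le r\le k$. Put $K=\lceil2e/\delta_k\rceil$ and $w_r=4(K+2)^{r-1}$. Let $L\le n/(2kw_k)$ be the largest integer for which every $a_r=\delta_rL$ is an integer. Then $L=\Omega_k(n)$, so we can choose $\alpha$ such that $|z|\le a_k/20$ for large $n$. The codes of Lemma~\ref{lem:code} for $a=a_r$ can be found in time $2^n\poly(n)$.

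We show by induction on $r\le k$ that the sums can be computed in time $2^n\poly(n)$ in the following situation. There are $r$ tables. They come with disjoint grids of $w_r$ rows of $x$-variables, and their spreads on these grids add up to at most $\eta_rL$. The case $r=k$, where $\eta_k=0$, is the lemma. Since $\eta_rL\le L/2$, each table has at most $2^{n+|z|-L}\le2^n$ monomials.

If $r=1$, we sum each monomial over $z$ and evaluate the result at all $x$.

Let $r\ge2$. Cut the grid of each $f_j$ into a grid $U_j$ of $(K-1)w_{r-1}$ rows and three grids of $w_{r-1}$ rows: a home, a slot and a spare. For $j<r$, let $X_j$ be the slot of $f_{j+1}$. Take $a_r$ variables $R$ from one of the spares. Apply Lemma~\ref{lem:split} and identity \eqref{eq:tele} to $f_1,\dots,f_{r-1}$. Each operation on tables takes time $2^{n+|z|-a_r}\poly(n)\le2^n\poly(n)$.

The $j$th summand contains $h_j$ and the unchanged table $f_{j+1}$. We replace these two by their product, with $X_j$ as its grid. The other tables use their homes as grids. The sum of the spreads grows by at most $a_r$, so it is at most $\eta_{r-1}L$. The induction hypothesis applies.

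Consider the remaining term $g_1\cdots g_{r-1}f_r$. The map $\Pi$ reads and changes only $x$-variables. So, up to a permutation of the outputs, we need the sums of $F\cdot G$, where $F=f_r\circ\Pi$ and $G=(g_1\cdots g_{r-1})\circ\Pi$. The table $G$ ignores $R$. Let $y$ be one row of the home of $f_r$, and write $x=(\rho,y,x')$. The table $F$ has degree at most $\eta_rL$ in $y$. Thus
\[
F=\sum_S y^S\,F_S(\rho,x',z),
\]
where $y^S$ ranges over at most $2^{H(\eta_r)L}\le2^{a_r/20}$ monomials. For each fixed $x'$,
\[
\sum_zF\cdot G=\sum_{(S,z)}F_S(\rho,x',z)\cdot\big(y^S\,G(y,x',z)\big).
\]
This is a matrix product with $2^{a_r}$ rows indexed by $\rho$, with $2^L$ columns indexed by $y$, and with inner dimension at most $2^{a_r/10}$. Over all $x'$, the matrices have $O(2^n)$ entries, and these can be computed in time $2^n\poly(n)$. Split the columns into groups of $2^{a_r}$ and apply Coppersmith's algorithm. This takes time $2^{a_r+L}\poly(n)$ for each $x'$, and $2^n\poly(n)$ in total.
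\end{proof}

\subsection{The \#SAT algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
If $t=0$, we use exhaustive search. Otherwise, choose any $t$ variables $u$, and let $x$ denote the other $n-t$. Write the input formula as $F(P_1,\dots,P_s)$, where the $P_i$ are the leaf protocols.

By Theorem~\ref{thm:approx}, we can compute a polynomial of degree $d=O(\sqrt s\log s\cdot t)$ within $2^{-t-3}$ of $F$. Round its coefficients to dyadic rationals with $\poly(n)$ bits. We obtain a polynomial $p$ within $2^{-t-2}$ of $F$.

Each $P_i$ is a sum of at most $2^D$ cylinder intersections. Expanding $p(P_1,\dots,P_s)$ gives at most $(s+1)^d2^{dD}$ weighted cylinder intersections. Index them by a string $z$ of length $O(d(D+\log s))=O(\gamma_kn)$, giving weight zero to unused indices. Then
\[
p(P_1,\dots,P_s)(x,u)=\sum_z\prod_{i=1}^kf_i(x,u,z),
\]
where $f_i$ ignores part $i$ of the partition, and $f_1$ carries the weights.

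Choose $\gamma_k$ small enough that $|u|+|z|\le\alpha(n-t)$, that each part contains at least $(n-t)/(2k)$ of the $x$-variables, and that $p$ and the $f_i$ can be computed in time $2^{n-t}\poly(n)$. Scale the weights to integers. Apply Lemma~\ref{lem:thin}, with $(u,z)$ as the summed variables, modulo $\poly(n)$ small primes. In time $2^{n-t}\poly(n)$ this gives $\sum_up(P_1,\dots,P_s)(x,u)$ for every $x$. Each such sum is within $1/4$ of the number of satisfying extensions of $x$. We round the sums to the nearest integers and add them up.
\end{proof}

\end{document}
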